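\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\DeclareMathOperator{\dimv}{\mathbf{dim}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rep}{rep}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BK}{{\mathbb K}}
\newcommand{\BS}{{\mathbb S}}
\newcommand{\BT}{{\mathbb T}}
\newcommand{\BV}{{\mathbb V}}
\newcommand{\BW}{{\mathbb W}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\cc}{{\mathbf c}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\hh}{{\mathbf h}}
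\newcommand{\frakb}{{\mathfrak b}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\bsmatrix}[1]{\left[\begin{smallmatrix}#1\end{smallmatrix}\right]}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\title{Tangent spaces of orbit closures for representations of extended Dynkin quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The orbit closure $\ov{\CO}_M$ of a quiver representation $M$ lies in a scheme $\CC_M$ defined by rank conditions. Bobi\'nski and Zwara showed that the two schemes have the same tangent spaces in Dynkin type $\mathbb D$. For extended Dynkin quivers this is false. We refine the rank conditions to divisibility conditions attached to nilpotent endomorphisms of indecomposable representations. They define a scheme $\CD_M$, which equals $\CC_M$ in the Dynkin case.

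We prove that $T_N\ov{\CO}_M=T_N\CD_M$ for every Dynkin or extended Dynkin quiver, every $M$ and every closed point $N$ of $\ov{\CO}_M$, in any characteristic. This describes all these tangent spaces in terms of homomorphisms and extensions. If $M$ has no preprojective or no preinjective direct summand, we show that even $\ov{\CO}_M=\CD_M$.
\end{abstract}

\section{Introduction and the main results}

We work over an algebraically closed field $\Bbbk$ of any characteristic. We write $\Bbbk[\eps]$ for the dual numbers and $D$ for the duality over $\Bbbk$. For a finite quiver $Q$, let $\rep(Q)$ be the category of its finite dimensional representations, and $\rep_Q^\dd$ the affine space of representations with dimension vector $\dd$. Given $M$ with $\dimv M=\dd$, the closure $\ov{\CO}_M$ of its $\GL_\dd$-orbit is regarded as a reduced subscheme of $\rep_Q^\dd$. We put $[X,Y]=\dim\Hom(X,Y)$ and $[X,Y]^1=\dim\Ext^1(X,Y)$, and denote the Euler form by $\langle X,Y\rangle$.

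The points of $\ov{\CO}_M$ are described by a theorem of Bongartz~\cite{Bdeg,Bext}.

\begin{thm}\label{bongartz}
Let $Q$ be a Dynkin or an extended Dynkin quiver. A point $N$ of $\rep_Q^\dd(\Bbbk)$ lies in $\ov{\CO}_M$ if and only if $[X,N]\geq[X,M]$ for every indecomposable $X$.\qed
\end{thm}

These inequalities bound the ranks of the maps
\[
\eta_{X,N}\colon\prod_{a\in Q_0}\Hom_\Bbbk(X_a,N_a)\to\prod_{\alpha\in Q_1}\Hom_\Bbbk(X_{s\alpha},N_{t\alpha}),
\qquad h\mapsto(h_{t\alpha}X_\alpha-N_\alpha h_{s\alpha}).
\]
The corresponding minors define the rank scheme $\CC_M$ of Riedtmann and Zwara~\cite{RZ}. Extending work of Lakshmibai and Magyar~\cite{LM}, they proved that $\CC_M=\ov{\CO}_M$ in type $\BA$. Our starting point is the following result of Bobi\'nski and Zwara~\cite{BZ}.

\begin{thm}\label{typeD}
If $Q$ is a Dynkin quiver of type $\mathbb D$, then $T_N\ov{\CO}_M=T_N\CC_M$ for all $M$ and all $N\in\ov{\CO}_M(\Bbbk)$.\qed
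\end{thm}

Two difficulties appear for extended Dynkin quivers. First, the equality fails already for one loop, as the rank conditions miss the trace~\cite[Example 3.7]{RZ}. Second, orbit closures need not be normal, or even unibranch~\cite{Zkr}.

We add equations as follows. A nilpotent endomorphism $\varphi$ of $X$ acts on the source of $\eta_{X,N}$ by $\varphi^*(h)=h\varphi$. Let $\lambda$ be a variable. For a commutative $\Bbbk$-algebra $R$, let $\CD_M(R)$ consist of those $N\in\rep_Q^\dd(R)$ for which
\begin{equation}\label{cond}
\text{the maximal minors of }\begin{bmatrix}\lambda-\varphi^*\\ \eta_{X,N}\end{bmatrix}\text{ are divisible by }\lambda^{[X,M]}\text{ in }R[\lambda],
\end{equation}
for all indecomposable $X$ and all nilpotent $\varphi\in\End(X)$. This is a closed $\GL_\dd$-subscheme. For $\varphi=0$ we recover the rank conditions. For $R=\Bbbk$ the greatest common divisor of the minors is $\lambda^{[X,N]}$. Hence $\ov{\CO}_M\subseteq\CD_M\subseteq\CC_M$, and the last two schemes have the same closed points. The conditions are modelled on the equations of Tanisaki and Weyman for nilpotent matrices~\cite{Ta,We}.

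\begin{thm}\label{main}
Let $Q$ be a Dynkin or an extended Dynkin quiver and $M\in\rep(Q)$. Then $\ov{\CO}_M(\Bbbk[\eps])=\CD_M(\Bbbk[\eps])$. Thus $T_N\ov{\CO}_M=T_N\CD_M$ for all $N\in\ov{\CO}_M(\Bbbk)$.
\end{thm}

Only $\varphi=0$ occurs for Dynkin quivers, so Theorem~\ref{typeD} is a special case. The statement does not hold for all quivers, since $\CC_M$ and $\ov{\CO}_M$ may have different closed points~\cite[Example 8.9]{RZ}.

To interpret the theorem, let $Z\in T_N\rep_Q^\dd$. The representation $E=\bsmatrix{N&Z\\0&N}$ is a self-extension of $N$, and we denote its class by $\zeta\in\Ext^1(N,N)$. The space $\Hom(X,E)$ is a $\Bbbk[\eps]$-module whose injective envelope is free of rank $[X,N]$. We put $\varphi^0=1$, also for $\varphi=0$.

\begin{cor}\label{formula}
Let $Q$ be as in Theorem~\ref{main} and $N\in\ov{\CO}_M(\Bbbk)$. Then $Z\in T_N\ov{\CO}_M$ if and only if for every indecomposable $X$ and every nilpotent $\varphi\in\End(X)$:
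\begin{enumerate}
\item[\textup{(1)}] $\zeta\circ f\circ\varphi^{[X,N]-[X,M]}=0$ for all $f\colon X\to N$;
\item[\textup{(2)}] the characteristic polynomial of an extension of $\varphi^*$ to the injective envelope of $\Hom(X,E)$ is divisible by $\lambda^{[X,M]}$.
\end{enumerate}
\end{cor}

In particular, $\ov{\CO}_M$ is smooth at $N$ exactly when these classes $\zeta$ form a space of dimension $[N,N]-[M,M]$.

On the way we determine the whole ideal of $\ov{\CO}_M$ in many cases, including all regular representations.

\begin{thm}\label{ideal}
Let $Q$ be an extended Dynkin quiver without oriented cycles. If $M$ has no preprojective or no preinjective direct summand, then $\ov{\CO}_M=\CD_M$. For Dynkin quivers and oriented cycles this holds for all $M$.
\end{thm}

When $M$ has summands of both kinds, we prove the equality of tangent spaces only, and not the reducedness of $\CD_M$.

Section~\ref{koszul} contains a vanishing theorem for quivers with relations. In Section~\ref{grass} we apply it to the conditions~\eqref{cond} with non-preprojective $X$. In Section~\ref{proofs} we combine the result with its dual and prove the main theorem. We use the standard theory of tame quivers~\cite[3.6]{Rin} and of their derived categories~\cite{Hap}.

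\section{Koszul complexes for quivers with relations}\label{koszul}

In this section $\Omega$ is a finite quiver with a finite family of relations. Each relation $\rho$ is a linear combination of paths of positive length from $s\rho$ to $t\rho$. We assume that the quotient $B$ of $\Bbbk\Omega$ by the relations is finite dimensional. Representations of $\Omega$ are not required to satisfy the relations.

\subsection{The vanishing theorem}

For $\Omega_0$-graded spaces $V$ and $W$ put
\begin{gather*}
C^0(V,W)=\prod_i\Hom(V_i,W_i),\qquad C^1(V,W)=\prod_\alpha\Hom(V_{s\alpha},W_{t\alpha}),\\
C^2(V,W)=\prod_\rho\Hom(V_{s\rho},W_{t\rho}),\qquad
\frakb(\dimv V,\dimv W)=\sum_j(-1)^j\dim C^j(V,W).
\end{gather*}
For $B$-modules these spaces form a complex with $H^0=\Hom_B(V,W)$ and $H^1=\Ext^1_B(V,W)$. Hence
\begin{equation}\label{tits}
\frakb(\dimv V,\dimv W)\geq\dim\Hom_B(V,W)-\dim\Ext_B^1(V,W).
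\end{equation}

Let $\dimv V=v$, $\BV_v=C^1(V,V)$ and $\BW_v=C^2(V,V)$. Evaluating the relations gives a map $\varrho\colon\BV_v\to\BW_v$. Let $\BK_v=\bigwedge^\bullet\BW_v^*\otimes\CO_{\BV_v}$ be its Koszul complex, placed in non-positive degrees. For a subset $I\subseteq\Omega_0$ we consider the group $H=\prod_{i\in I}\GL(V_i)$ and its character $\chi_v=\prod_{i\in I}\det_i^{\frakb(v,e_i)}$, where the $e_i$ are the unit vectors. We write $R\Gamma_H$ for equivariant hypercohomology.

\begin{prop}\label{quant}
Assume that $\frakb(v,e_i)\leq0$ for all $i\in I$. Let $\BV_v^{\mathrm{st}}$ be the open set of representations having no non-zero quotient supported in $I$. Then the restriction $R\Gamma_H(\BV_v,\BK_v)\to R\Gamma_H(\BV_v^{\mathrm{st}},\BK_v)$ is an isomorphism.
\end{prop}

As in Teleman's quantization theorem~\cite{Te}, we study local cohomology along unstable strata. Weights alone do not suffice here, because $\frakb(u,u)$ need not be positive.

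Let $\theta$ be an integral linear form on dimension vectors. Let $\BT_v\subseteq\BV_v$ be the open set of representations all of whose quotients have $\theta\leq0$. Let $\BF_v$ be the open set of those all of whose non-zero subrepresentations have $\theta>0$. There are no non-zero maps from the first kind to the second. Each $V$ has a unique subrepresentation $V'$ of the first kind with $V''=V/V'$ of the second kind, namely the largest subrepresentation minimizing $\theta$.

Let $\Sigma_u\subseteq\BV_v$ be the locus where $\dimv V''=u$. Order the vectors $u$ totally, refining the lexicographic order of the pairs $(\theta(u),-\sum u_i)$. The union of the $\Sigma_{u'}$ with $u'\geq u$ consists of the representations with a quotient of dimension vector $\geq u$ in this order, so it is closed. Thus $\Sigma_u$ is closed in the open set $\BV_{\leq u}=\bigcup_{u'\leq u}\Sigma_{u'}$.

Consider the smooth variety of points of $\BV_{\leq u}$ equipped with a quotient of dimension vector $u$. Its projection to $\BV_{\leq u}$ is proper and injective, and it is unramified since $\Hom(V',V'')=0$. So $\Sigma_u$ is smooth. It is induced, from the stabilizer of a graded subspace $V'$, by
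\[
\Sigma'_u=\BT_{v-u}\times\BF_u\times C^1(V'',V').
\]
On $\Sigma'_u$ the normal bundle $\CN$ of $\Sigma_u$ fits in an exact sequence
\begin{equation}\label{normal}
0\to C^0(V',V'')\otimes\CO\to C^1(V',V'')\otimes\CO\to\CN\to0.
\end{equation}

Call an invariant open set $O\subseteq\BV_u$ \emph{null} if $R\Gamma_{\GL_u}(O,\BK_u\otimes\chi_u\otimes F)=0$ for every polynomial representation $F$ of $\GL_u$.

\begin{lem}\label{stratum}
Assume that $u$ is supported in $I$ and $\BF_u$ is null. For each polynomial $H$-module $F$, the $H$-equivariant local cohomology of $\BK_v\otimes\chi_v\otimes F$ along $\Sigma_u\subseteq\BV_{\leq u}$ vanishes.
\end{lem}

\begin{proof}
Let $\mathsf P\subseteq H$ be the stabilizer of $V'$, and $\mathsf L=H'\times\GL_u$ its Levi factor. Call an $\mathsf L$-module \emph{positive} if it is polynomial over $\GL_u$. The modules $F$, $C^j(V',V'')$ and $C^j(V'',V')^*$ are positive.

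The only non-zero local cohomology sheaf of $\CO$ along $\Sigma_u$ has an exhaustive filtration with factors $\det\CN\otimes\mathsf D^i\CN$, where $\mathsf D^i$ denotes divided powers. Write $C^j=C^j(V',V'')$. By~\eqref{normal}, the algebra $\mathsf D(C^1)\otimes\CO$ is locally free over $\mathsf D(C^0)\otimes\CO$. Hence the normalized bar complex, with terms $\mathsf D(C^1)\otimes\mathsf D^{>0}(C^0)^{\otimes n}\otimes\CO$, resolves $\mathsf D\CN$. It is finite in each degree. So it is enough to prove
\begin{equation}\label{goal}
R\Gamma_{\mathsf P}(\Sigma'_u,\BK_v\otimes\chi\otimes F')=0,\qquad\chi=\chi_v\otimes\det C^1\otimes(\det C^0)^{-1},
\end{equation}
for finite dimensional $\mathsf P$-modules $F'$ which are positive.

The module $\Bbbk[\mathsf P/\mathsf L]=\Bbbk[C^0(V'',V')]$ is positive. Resolving by its tensor powers, we may replace $\mathsf P$ by $\mathsf L$ in~\eqref{goal}. Next, filter by the powers of the ideal of $\BT_{v-u}\times\BF_u$ in $\Sigma'_u$. High powers contribute nothing, because the scalars of $\GL_u$ act on the corresponding terms with positive weights. The factors only add the positive modules $\operatorname{Sym}^iC^1(V'',V')^*$. So we may also replace $\Sigma'_u$ by $\BT_{v-u}\times\BF_u$.

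There $\BK_v$ is the tensor product of $\BK_{v-u}\boxtimes\BK_u$ with the exterior algebras of $C^2(V'',V')^*$ and $(C^2)^*$, which carry the zero differential. The first algebra is positive, and the second is $(\det C^2)^{-1}$ times a positive module. Finally, the restriction of $\chi\otimes(\det C^2)^{-1}$ to $\GL_u$ has exponents $\frakb(v,e_i)-\frakb(v-u,e_i)$, so it equals $\chi_u$. Now pass to the $\mathsf L$-composition factors of the coefficients and apply the K\"unneth formula.
\end{proof}

\begin{lem}\label{null}
For $u\neq0$ and every $\theta$, the set $\BF_u$ is null.
\end{lem}

\begin{proof}
We use induction on $\sum u_i$. By Lemma~\ref{stratum} with $I=\Omega_0$, for any $\theta$ only the strata $\BT_u$ and $\BF_u$ can contribute to $R\Gamma_{\GL_u}(\BV_u,\BK_u\otimes\chi_u\otimes F)$. At most one of them is non-empty. It therefore suffices to show that $\BV_u$ is null.

If $\frakb(u,u)>0$, this holds because the scalars act on the complex with positive weights. Otherwise take $\theta=\frakb(u,-)$, so that $\BF_u$ is empty. We claim that $\BT_u$ contains no $B$-module, so that $\BK_u$ is exact on it. This is the Ext-injective argument of Auslander and Smal\o~\cite{AS}. Suppose $V\in\BT_u$ is a $B$-module. Let $W$ be its injective envelope and $W'\subseteq W$ the subrepresentation defined above. As $\Hom(V,W/W')=0$, we have $V\subseteq W'$ and $\Ext^1_B(V,W')=0$. Then $\theta(W')>0$ by~\eqref{tits}, which is impossible.
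\end{proof}

\begin{proof}[Proof of Proposition~\ref{quant}]
Put $\theta(e_i)=1$ for $i\in I$ and $\theta(e_i)=-1-\sum v_j$ otherwise. Then $\Sigma_0=\BV_v^{\mathrm{st}}$, and $\Sigma_u$ is empty unless $u$ is supported in $I$. By assumption $F=\chi_v^{-1}$ is polynomial. Apply Lemmas~\ref{stratum} and~\ref{null}.
\end{proof}

\subsection{Invariants}

Let $\sigma_j(z)$ be the trace of $\bigwedge^jz$. We need the following results of Donkin~\cite{Do} and, for the description of the kernel, of Zubkov~\cite{Zu}.

\begin{thm}\label{DZ}
For any quiver, $\Bbbk[\BV_v]$ has a good filtration, and $\Bbbk[\BV_v]^{\GL_v}$ is generated by the functions $\sigma_j$ of oriented cycles. If $v\leq w$, the restriction $\Bbbk[\BV_w]^{\GL_w}\to\Bbbk[\BV_v]^{\GL_v}$ is onto. Its kernel is generated by the functions $\sigma_j(z)$, where $z$ is a linear combination of non-trivial cycles at a vertex $i$ and $j>v_i$.\qed
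\end{thm}

Vertices with $v_i=0$ are allowed: by the description of the generators, killing all $\sigma_j(z)$ at $i$ amounts to deleting $i$.

\begin{lem}\label{bar}
The complex $R\Gamma_H(\BV_v,\BK_v)$ has no cohomology in positive degrees, and $\Bbbk[\BV_v]^H$ maps onto its $H^0$. Each element of the kernel has the form $g(x,\varrho(x))$, where $g\in\Bbbk[\BV_v\times\BW_v]^H$ and $g(x,0)=0$.
\end{lem}

\begin{proof}
Consider the normalized bar complex of $\varrho$, with terms $\Bbbk[\BV_v]\otimes\Bbbk[\BW_v]_{>0}^{\otimes n}$. Filter it by the total degree in $\BW_v$ and take the bounded subcomplex of degree at most $\dim\BW_v$. Antisymmetrization maps $\BK_v$ to this subcomplex. The map is a filtered quasi-isomorphism, since $\operatorname{Tor}^{\Bbbk[\BW_v]}(\Bbbk,\Bbbk)=\bigwedge\BW_v^*$. The terms of the subcomplex are direct summands of coordinate rings of representation spaces of quivers. So they have good filtrations and are $H$-acyclic. Their invariants therefore compute $R\Gamma_H(\BV_v,\BK_v)$, and the claims follow.
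\end{proof}

\section{Grassmannians of subfunctors}\label{grass}

In this section $Q$ is a Dynkin or an extended Dynkin quiver without oriented cycles.

\subsection{The equations}

For $N\in\rep_Q^\dd(R)$, the cokernel $\Lambda$ of the transpose of $\eta_{X,N}$ represents the functor $\Hom(X,N\otimes_R-)$. It is an $R[\lambda]$-module, with $\lambda$ acting through $\varphi$. The minors in~\eqref{cond} generate its zeroth Fitting ideal. We may therefore replace $(\eta_{X,N},\varphi^*)$ by the transpose $(\eta,\phi)$ of any finite free presentation of $\Lambda$ over $R$ together with a lift of $\varphi$. If $\det(\lambda-\phi)=\lambda^n$, the maximal minors are $\pm\lambda^n$ times the minors of all sizes of $\eta(\lambda-\phi)^{-1}$. Divisibility by $\lambda^m$ then means that
\begin{equation}\label{poles}
\text{all minors of }\eta(\lambda-\phi)^{-1}\text{ have poles of order at most }n-m.
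\end{equation}

\begin{lem}\label{dual}
The duality $D$ identifies $\CD_M$ with $\CD_{DM}$.
\end{lem}

\begin{proof}
For projective $X$ the condition is empty. Otherwise lift $\varphi$ to nilpotent endomorphisms of a minimal projective resolution $P_1\to P_0$ of $X$. Applying $\Hom(-,N)$ we get $\eta$, $\phi_0$ and $\phi_1$ with $\eta(\lambda-\phi_0)^{-1}=(\lambda-\phi_1)^{-1}\eta$. The $\phi_i$ are block triangular with constant nilpotent diagonal blocks. So~\eqref{poles} applies, and $n-m$ is the rank of $\eta$ at $M$. Transposing gives the condition on $DN$ attached to $D\tau X$ and $D\tau\varphi$.
\end{proof}

\begin{lem}\label{first}
Let $\Lambda=\Bbbk[\eps]^h/\eps\Lambda_0$, where $\Lambda_0\subseteq\Bbbk^h$. Let $\lambda$ act on $\Lambda$ through a matrix $\phi=\phi_0+\eps\phi_1$ with $\phi_0$ nilpotent, and let $m\leq h$. The zeroth Fitting ideal of $\Lambda$ lies in $(\lambda^m)$ if and only if $\phi_0^{h-m}\Lambda_0=0$ and $\lambda^m$ divides $\det(\lambda-\phi)$.
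\end{lem}

\begin{proof}
By Cramer's rule the ideal is generated by $\det(\lambda-\phi)$ and the coordinates of the vectors $\eps\sum_{i<h}\lambda^{h-1-i}\phi_0^iz$, where $z\in\Lambda_0$.
\end{proof}

For the point $N+\eps Z$ we have $\Lambda=D\Hom(X,E)$, and $\Lambda_0\subseteq D\Hom(X,N)$ is the annihilator of $\{f:\zeta f=0\}$. Thus the conditions of Corollary~\ref{formula} describe $T_N\CD_M$, for any quiver. So the corollary follows from Theorem~\ref{main}.

\subsection{Subcategories closed under quotients}

Let $\CA\subseteq\rep(Q)$ be a full subcategory which is closed under direct sums and quotients, contains the injectives, and has finitely many indecomposables. By an $\CA$-module we mean a contravariant linear functor from $\CA$ to finite dimensional spaces, such as $\hat X=\Hom(-,X)$. Since $\CA$ has cokernels, its global dimension is at most $2$. We write $X_\CA$ for the largest subrepresentation of $X$ lying in $\CA$.

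Present $\CA$-modules as representations of the ordinary quiver of $\CA$ bound by an ideal $\mathfrak i$. Choose relations lifting a basis of $\mathfrak i/(\mathfrak{ri}+\mathfrak{ir})$, where $\mathfrak r$ is the arrow ideal. They are counted by the groups $\Ext^2$ between simple modules~\cite{Bquad}, so the associated form $\frakb$ is the Euler form of $\CA$. We can arrange that they generate $\mathfrak i$. Indeed, every oriented cycle stays inside a tube. Tubes are graded, being mesh categories, so there we choose homogeneous arrows and relations. Then the ideal generated by the relations contains all long paths, and Nakayama's lemma applies.

Fix $M_0\in\CA$ and an injective representation $J$ such that $q_X=[X,J]-[X,M_0]\geq0$ for all $X\in\CA$. Let $\Gr$ be the Grassmannian of submodules $U\subseteq\hat J$ with the dimension vector of $\hat M_0$. Grassmannians of this kind were used by Zwara~\cite{Zuni}. The quotient construction below is related to those of Kraft and Procesi~\cite{KP} and of Crawley-Boevey and Sauter~\cite{CS}.

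Fix $A_0\in\CA$ so large that each $U\in\Gr$ is the image of $\hat\pi$ for some $\pi\colon A_0\to J$. Put $A'=\ker\pi$ and $A_1=A'_\CA$. Then we have a projective resolution
\[
0\to\hat A_1\to\hat A_0\to U\to0.
\]
The Cartan matrix of $\CA$ is invertible, so $A_0\simeq A_1\oplus M_0$. As $J$ is injective, $\Ext^1(U,\hat J)=0$, and hence $\Ext^1(U,\hat J/U)=0$. Thus $\Gr$ is smooth of dimension $[M_0,J]-[M_0,M_0]$.

For $G\in\rep(Q)$ choose an exact sequence $0\to G\to G^0\to G^1\to0$ whose first map is a left $\CA$-approximation. Then $G^1\in\CA$. Put
\[
U_G=U\otimes_\CA\Hom(G,-)=U(G^0)/U(G^1)=\Hom(G,A_0)/\Hom(G,A_1).
\]
These spaces form a vector bundle on $\Gr$, with a natural map to $\Hom(G,J)$. Taking $G$ projective, we obtain a family of representations $M_U\simeq A_0/A_1$ in $\CA$ and a map $\psi\colon M_U\to J$. Every element of $U$ factors through $\psi$. If $\Ext^1(G,\CA)=0$, then $U_G=\Hom(G,M_U)$.

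A point $p$ of the affine space $\BA_G=D\Hom(G,J)$ gives maps $p_X\colon\Hom(X,J)\to D\Hom(G,X)$. Let $\CI_G\subseteq\Bbbk[\BA_G]$ be the ideal expressing that the minors of $p_X(\lambda-\varphi^*)^{-1}$ have poles of order at most $q_X$, for all indecomposable $X\in\CA$ and nilpotent $\varphi$. Let $\BS_G$ be the Koszul complex on $\Gr\times\BA_G$ of the composition $U_G\to\Hom(G,J)\xrightarrow{p}\Bbbk$.

\begin{prop}\label{sections}
We have $H^i(\Gr\times\BA_G,\BS_G)=0$ for $i>0$. The map $\Bbbk[\BA_G]\to H^0(\Gr\times\BA_G,\BS_G)$ is onto, and its kernel is contained in $\CI_G$.
\end{prop}

\begin{proof}
Add two vertices $a$ and $b$ to the quiver of $\CA$. Add an arrow $a\to X$ for each indecomposable summand $X$ of $J$, and an arrow $X\to b$ for each indecomposable summand of $G^0$. For each indecomposable summand of $G^1$ add the corresponding component of $V(G^1)\to V(G^0)\to V_b$ as a relation. We get a quiver $\Omega$ and a finite dimensional algebra $B$. Let $I$ be the set of old vertices, $v_X=q_X$ and $v_a=v_b=1$. Then $-\frakb(v,e_X)$ is the multiplicity of $X$ in $M_0$, so Proposition~\ref{quant} applies.

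On $\BV_v^{\mathrm{st}}$ the old relations define a principal $H$-bundle over the total space of $D(\hat J/U)(G^0)$. By the formula for $\dim\Gr$, they form a regular sequence. What remains of $\BK_v$ is the Koszul complex $\bigwedge F_1\otimes\operatorname{Sym}F_0$ on $\Gr$ attached to the two-term complex
\[
(F_1\to F_0)=\bigl((\hat J/U)(G^1)\to(\hat J/U)(G^0)\bigr).
\]
This two-term complex and $U_G\to\Hom(G,J)$ are both quotients of
\[
\bigl(U(G^0)\oplus\hat J(G^1)\bigr)/U(G^1)\to\hat J(G^0)
\]
by exact complexes of subbundles. So their Koszul complexes are quasi-isomorphic, and
\[
R\Gamma_H(\BV_v,\BK_v)\simeq R\Gamma(\Gr\times\BA_G,\BS_G).
\]

To apply Theorem~\ref{DZ}, we identify $a$ with $b$; then $H$-invariants are $\GL_v$-invariants. They are generated by the paths from $a$ to $b$ and the functions $\sigma_j$, $j>0$, of cycles through old vertices. The former act on $\BS_G$ as elements of $\Hom(G,J)$. The latter act by zero, since the cycles are nilpotent and $\Gr$ is reduced. Lemma~\ref{bar} now gives the vanishing and the surjectivity.

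Let $R=\Bbbk[\BA_G]/\CI_G$. The module $\hat J\otimes R$, with its generators and the universal form $p$, is a point $\tilde V\in\BV_w(R)$ with $w\geq v$ and $\varrho(\tilde V)=0$. A linear combination $z$ of non-trivial cycles at $X$ acts on $\tilde V$ as $\varphi^*+c\,p_X$, with $\varphi$ nilpotent and $c$ a matrix over $R$. This is because every path from $X$ to $b$ factors through $p_X$. Therefore
\[
\det(\lambda-z)=\lambda^{w_X}\det\bigl(1-c\,p_X(\lambda-\varphi^*)^{-1}\bigr)
\]
is divisible by $\lambda^{w_X-v_X}$, by the Cauchy--Binet formula. So the kernel of $\Bbbk[\BV_w]^{\GL_w}\to\Bbbk[\BV_v]^{\GL_v}$ vanishes at $\tilde V$.

Suppose that $f\in\Bbbk[\BA_G]$ maps to zero in $H^0$. Write it as a polynomial $\tilde f$ in paths from $a$ to $b$. By Lemma~\ref{bar}, $\tilde f=g(x,\varrho(x))$ on $\BV_v$. By Theorem~\ref{DZ}, $g$ lifts to an invariant $\tilde g$ on $\BV_w\times\BW_w$ with $\tilde g(x,0)=0$. The invariant $\tilde f-\tilde g(x,\varrho(x))$ restricts to zero on $\BV_v$, and its value at $\tilde V$ is the class of $f$. Hence $f\in\CI_G$.
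\end{proof}

Now let $N_0$ satisfy $[X,N_0]\geq[X,M_0]$ for all $X\in\CA$. Its dimension vector may differ from that of $M_0$. The representations $N$ of dimension vector $\dimv N_0$ have standard injective resolutions
\[
0\to N\to J\xrightarrow{p_N}J'\to0,
\]
where $J$ and $J'$ do not depend on $N$. We use this $J$ from now on, and take the projective $P$ with $\Hom(-,J')=D\Hom(P,-)$. Then $\BA_P=\Hom(J,J')$.

One linear projection splits all the inclusions $N\to J$. So $p_{N_0}$ has an affine open neighbourhood $S\subseteq\BA_P$, consisting of epimorphisms, on which the kernels $N_p$ are trivialized in such a way that $N_{p_N}=N$. Let $\CX\subseteq S$ be defined by $\CI_P$. By~\eqref{poles}, this means imposing~\eqref{cond} on $N_p$ for $X\in\CA$, with exponents $[X,M_0]$. Let $\CY\subseteq\Gr\times S$ be the zero scheme of the section $p\psi$ of $\Hom(M_U,J')$. The Koszul complex of this section is $\BS_P$. For a point $y=(U,p)$ of $\CY$ put
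\[
K=\ker\psi=A'/A_1,\qquad W=\operatorname{im}\psi\in\CA,\qquad C=N_p/W.
\]

\begin{lem}\label{smooth}
If $\Ext^1(K,N_p)=0$, then the section $p\psi$ is transversal to zero at $y$.
\end{lem}

\begin{proof}
A map $\xi\colon M_U\to J$ gives a tangent vector to $\Gr$, along which $M_U$ is constant and $\psi$ becomes $\psi+\eps\xi$. The differential of the section sends $(\xi,p')$ to $p\xi+p'\psi$. The maps $p'\psi$ are exactly those which vanish on $K$. Since $\Hom(M_U,J)\to\Hom(K,J)\to\Hom(K,J')$ has cokernel $\Ext^1(K,N_p)$, the differential is onto.
\end{proof}

\subsection{Application to extended Dynkin quivers}\label{tame}

Let $Q$ be extended Dynkin with minimal imaginary root $\hh$. The defect $\langle\hh,-\rangle$ is positive on preinjective representations. Put
\[
\cc=\dimv N_0-\dimv M_0,\qquad r=\langle\hh,\cc\rangle.
\]
We consider three cases:
\begin{enumerate}
\item[(a)] $M_0$ has no preprojective summand and $\cc=0$;
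\item[(b)] $M_0$ and $N_0$ have no preprojective summand and $r\geq0$;
\item[(c)] $M_0$ and $N_0$ are preinjective.
\end{enumerate}
In cases (b) and (c) we shrink $S$ so that all $N_p$ share the stated property of $N_0$.

We now choose $\CA$. It can be made to contain any given finite set of non-preprojective indecomposables (preinjective ones in case (c)), and we include the summands of $M_0$ in this set. Fix a finite set of \emph{special} tubes, containing the non-homogeneous tubes and those meeting the given set. The other tubes, and the representations in them, are called \emph{ordinary}.

In case (c), $\CA$ will contain no regular representation. In cases (a) and (b), choose in each special tube a simple regular representation $\Theta$ such that
\begin{equation}\label{ray}
\langle X,\cc\rangle\geq\min(r,1)\quad\text{for every indecomposable regular $X$ with regular socle $\Theta$.}
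\end{equation}
This is the cycle lemma. For a simple regular $\Theta_0$, the sequence $\langle\tau^{-i}\Theta_0,\cc\rangle$, $i\geq0$, is periodic with sum $r$ over a period. We start right after a minimum of its partial sums, taking the last minimum if $r>0$. Next choose a long indecomposable with regular top $\tau\Theta$, and put all its regular subquotients into $\CA$. If $X$ lies in the tube but not in $\CA$, then $X/X_\CA$ has regular socle $\Theta$. Moreover, we may assume that $X_\CA$ is longer than all regular summands of $M_0$.

By $\tau$-periodicity, the trace of the chosen regular representations in an indecomposable preinjective has dimension bounded by some constant $d_0$. Add to $\CA$ a finite set of indecomposable preinjectives which is closed under successors. We require it to contain the injectives and all those of dimension at most $d_0+\dim M_0$. The resulting additive category $\CA$ is closed under quotients. As $\dim K\leq\dim M_0$, all preinjective summands of $A'$ lie in $\CA$. Consequently, each indecomposable summand of $K$ is preprojective, ordinary, or special with regular socle $\Theta$.

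For an object $V$ of the derived category, let $\mu(V)$ be the number of ordinary tubes containing a shift of a summand of $V$. Put
\[
\gamma(V)=[V,V]^1-\mu(V)\geq0.
\]
All components of $\CY$ have dimension at least
\[
e=[J,J']+\langle M_0,N_0\rangle-[M_0,M_0].
\]
By the codimension of a constructible subset of $\CY$ we mean $e$ minus its dimension. Up to a permutation of the ordinary tubes there are finitely many isomorphism classes of pairs $(A',C)$. This divides $\CY$ into finitely many \emph{pieces}, in each of which $(A',C)$ depends on $\mu(K\oplus C)$ parameters.

\begin{lem}\label{codim}
The codimension of a piece is at least
\[
\kappa=[A',A']-[A',A_1]+\langle K,\cc\rangle+[C,C]^1-\mu(K\oplus C).
\]
The locus with fixed $A'$ and $C$ has codimension at least $\kappa+\mu(K\oplus C)$.
\end{lem}

\begin{proof}
It is enough to prove the second claim. We count the pairs $(\pi,p)$. The subrepresentations of $A_0$ isomorphic to $A'$ depend on $[A',A_0]-[A',A']$ parameters, and the embeddings of $W$ in $J$ on $[W,J]$ parameters. As $J/W$ is injective, the epimorphisms $J/W\to J'$ with kernel $C$ depend on
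\[
[C,J/W]-[C,C]+[J',J']=[J,J']-[W,J']-[C,C]^1
\]
parameters. Each $U$ comes from an open set of maps $\pi$ in $U(A_0)$, which has dimension $[A_0,M_0]$. Since $A_0\simeq A_1\oplus M_0$, the codimension is at least
\[
[A',A']-[A',A_1]+\langle K,N_0\rangle-\bigl([A',M_0]-[A_1,M_0]\bigr)+[C,C]^1.
\]
For each indecomposable summand $X$ of $A'$ we have $[M_0,\tau X]=[M_0,\tau X_\CA]$, by the choice of $\CA$. So $[A',M_0]^1=[A_1,M_0]^1$, and the difference in parentheses equals $\langle K,M_0\rangle$.
\end{proof}

The number $[A',A']-[A',A_1]$ is the rank of $\End(A')\to\Hom(A',K)$. It is at least the number of indecomposable summands of $K$. Write $K=K_P\oplus K_R$ with $K_P$ preprojective and $K_R$ regular. Then $K_P$ is a summand of $A'$, and it contributes $[K_P,K]$ to this rank. Let $s$ be the number of special indecomposable summands of $K$, and $\nu$ the number of ordinary tubes meeting both $K$ and $C$. Using $\cc=\dimv C-\dimv K$, we obtain
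\begin{align}
\kappa&\geq[K_P,K]+s+\nu+\gamma(C)&&\text{in case (a),}\label{ka}\\
\kappa&\geq\gamma(K_P[1]\oplus C)+s+\nu+\langle K_R,\cc\rangle&&\text{in case (b),}\label{kb}\\
\kappa&=\gamma(K[1]\oplus C)&&\text{in case (c).}\label{kc}
\end{align}
For~\eqref{kb} we used $[K_P,K]+\langle K_P,\cc\rangle=[K_P,K_P]^1+[K_P,C]$. For~\eqref{kc} we used $A'=A_1\oplus K$ and $[K,C]^1=0$. By~\eqref{ray}, all terms on the right are non-negative.

\begin{prop}\label{reduced}
In cases \textup{(a)--(c)}, $\CY$ is a reduced local complete intersection resolved by $\BS_P$. The scheme $\CX$ is reduced and is the image of $\CY$. The same holds if $Q$ is Dynkin and $\CA=\rep(Q)$.
\end{prop}

\begin{proof}
In case (c), Lemma~\ref{smooth} applies at every point. It also does in the Dynkin case, where $K=0$.

In cases (a) and (b) we have $\kappa\geq0$, so $\CY$ has the expected dimension. It suffices to show that it is smooth where $\kappa=0$. There $s=\nu=0$, and $C$ has no preprojective summand. The latter is clear in case (b). In case (a), $K$ is ordinary, so $\dimv C$ is a multiple of $\hh$. As $\gamma(C)=0$, the non-ordinary part of $C$ is rigid, hence zero. In both cases we get $\Ext^1(K,W\oplus C)=0$, and Lemma~\ref{smooth} applies.

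By Proposition~\ref{sections}, the radical ideal $\ker(\Bbbk[S]\to H^0(\CY,\CO))$ is contained in the ideal of $\CX$. Conversely, $\CI_P$ vanishes on the image of $\CY$, because $U(X)\subseteq\Hom(X,N_p)$.
\end{proof}

We also need a version with coefficients.

\begin{prop}\label{linear}
In cases \textup{(a)--(c)}, assume that $\Ext^1(G,\CA)=0$ and $\Ext^1(G,N_p)=0$ for all $p\in S$. Let $\mathcal F$ be the complex $\Hom(G,M_U)\to\Hom(G,N_p)$ on $\CY$, in degrees $-1$ and $0$. Then $H^i(\CY,\mathcal F)=0$ for $i>0$, and the map
\[
H^0(S,\Hom(G,N_p))\to H^0(\CY,\mathcal F)
\]
is onto. The value at $N_0$ of any element of its kernel is a sum of maps $f\varphi^{[X,N_0]-[X,M_0]}g$, where $X\in\CA$ is indecomposable, $\varphi\in\End(X)$ is nilpotent, $g\colon G\to X$ and $f\colon X\to N_0$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{sections} to $P\oplus G$, take the part of degree one with respect to the scalars of $G$, and restrict to $S$. By Proposition~\ref{reduced}, we get the cohomology of $\Hom(G,M_U)\to\Hom(G,J)$ on $\CY$. The inclusion $\Hom(G,N_p)\subseteq\Hom(G,J)$ splits over $S$, so $\mathcal F$ is a direct summand of this complex. This proves the first two claims.

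Let $z\in\BA_G$ vanish on all the maps listed. By Lemma~\ref{first}, the ideal $\CI_{P\oplus G}$ vanishes at the $\Bbbk[\eps]$-point $(p_{N_0},\eps z)$. Indeed, here $\phi$ is constant, and $\Lambda_0\subseteq D\Hom(X,N_0)$ consists of the forms $f\mapsto z(fg)$. So $z$ kills the values at $N_0$ of the elements of the kernel, which proves the last claim.
\end{proof}

\section{Schemes of representations}\label{proofs}

By noetherianity, finitely many of the inequalities in Theorem~\ref{bongartz} describe $\ov{\CO}_M(\Bbbk)$. We fix such a finite set and call the corresponding $X$ \emph{test representations}. Recall that for $\dimv N=\dimv M$ we have $[X,N]-[X,M]=[N,\tau X]-[M,\tau X]$.

\subsection{Defining ideals}

\begin{proof}[Proof of Theorem~\ref{ideal}]
Assume first that $Q$ has no oriented cycles. In the extended Dynkin case we may suppose, by Lemma~\ref{dual}, that $M$ has no preprojective summand. Let $M_0=M$ and $N_0\in\CD_M(\Bbbk)$. Apply Proposition~\ref{reduced} with $\CA$ containing the test representations. The map $N\mapsto p_N$ sends a neighbourhood of $N_0$ in $\CD_M$ to $\CX$. The map $p\mapsto N_p$ sends the reduced scheme $\CX$ to $\ov{\CO}_M$. Their composition is the inclusion, so $\CD_M\subseteq\ov{\CO}_M$.

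If $Q$ is an oriented cycle, split one vertex into a source and a sink, and join them by a new arrow from the source to the sink. Letting this arrow act as the identity gives a full embedding $\iota$ into the regular representations of an extended Dynkin quiver without oriented cycles. The open set where the arrow is invertible is the product of $\rep_Q^\dd$ and a general linear group. Hence $\iota^{-1}(\ov{\CO}_{\iota M})=\ov{\CO}_M$ as schemes. An indecomposable outside the image of $\iota$ is preprojective or has no maps to $\iota M$. In either case it imposes no condition on this open set. So $\iota^{-1}(\CD_{\iota M})=\CD_M$, and the first part applies.
\end{proof}

\subsection{Extensions across the tubes}

From now on $Q$ is extended Dynkin without oriented cycles and $N\in\ov{\CO}_M(\Bbbk)$. Write
\[
M=M_1\oplus M_2,\qquad N=N_1\oplus N_2,
\]
where $M_2$ and $N_2$ are the preprojective parts. Put
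\[
\cc=\dimv N_1-\dimv M_1=\dimv M_2-\dimv N_2,\qquad r=\langle\hh,\cc\rangle.
\]
For a general homogeneous simple regular $R$ we have $r=[R,N]-[R,M]\geq0$.

We apply Subsection~\ref{tame} to $(M_1,N_1)$ in case (b), and to $(DM_2,DN_2)$ in case (c), with corresponding special tubes. We get $\CA_i$, $S_i$, $\CX_i$ and $\CY_i$ for $i=1,2$. We require that $X\in\CA_1$ for each non-preprojective test representation $X$, and $D\tau X\in\CA_2$ for each preprojective one. After dualizing the second family, we have maps
\[
\psi_1\colon M_1'\to N_1'\ \text{ over }\CY_1,\qquad\psi_2\colon N_2'\to M_2'\ \text{ over }\CY_2.
\]
There are no non-zero maps from $M_1'\oplus N_1'$ to $M_2'\oplus N_2'$. So
\begin{equation}\label{complex}
\Ext^1(N_1',N_2')\to\Ext^1(M_1',N_2')\oplus\Ext^1(N_1',M_2')\to\Ext^1(M_1',M_2')
\end{equation}
is a complex of vector bundles on $\CY_1\times\CY_2$, in degrees $0$, $1$, $2$. Let $L_i$ be the cone of $\psi_i$ at a given point; both cones have class $\cc$. The cohomology of the fibre of~\eqref{complex} is
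\[
E^j=\Hom(L_1,L_2[j]).
\]

\begin{lem}\label{points}
The middle term of every extension $\zeta'\in E^0$ lies in $\ov{\CO}_M$.
\end{lem}

\begin{proof}
Call it $N'$. For $X\in\CA_1$, the maps in $U(X)\subseteq\Hom(X,N_1')$ factor through $\psi_1$. As $\zeta'\psi_1=0$, they lift to $N'$. So $[X,N']\geq[X,M_1]=[X,M]$. Dually, $[N',X]\geq[M,X]$ if $DX\in\CA_2$. This covers all test representations.
\end{proof}

Let $\CH$ be the class of direct sums of regular representations, preinjective representations, and shifts $X[1]$ of preprojective ones. A high power of $\tau$ turns finitely many objects of $\CH$ into representations. So $\Ext^2$ vanishes on $\CH$, and a rigid object $L\in\CH$ is determined by its class. If $V\in\CH$ is a different object of the same class, then
\begin{equation}\label{strict}
[V,L]^1<[V,V]^1\quad\text{and}\quad[L,V]^1<[V,V]^1.
\end{equation}
Indeed, viewed as representations, $L$ degenerates to $V$. By~\cite{Zext} there is a non-split exact sequence $0\to V'\to V'\oplus L\to V\to0$. It gives $[V,L]<[V,V]$, and hence the first inequality. The second is dual.

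\begin{lem}\label{plus}
Let $V\in\CH$ be rigid of defect $1$. There is a rigid $V^+\in\CH$ of class $\dimv V+\hh$, and $[V,V^+]^1=0=[V^+,V]^1$. For each ordinary simple regular $R$ there is a map $V^+\to V$ which is non-zero on $\Hom(R,-)$.
\end{lem}

\begin{proof}
We treat $V$ as a representation. Take an ordinary simple regular $R'\not\simeq R$. Then $[V,R']^1=1$ and $[V,R']=0=[R',V]^1$. Let $0\to R'\to V^+\to V\to0$ be non-split. The long exact sequences give $[V,V^+]^1=0=[V^+,V]^1$ and $[R',V^+]^1=[V^+,R']=0$. So $V^+$ is rigid. Finally, $\Hom(R,V^+)\to\Hom(R,V)\simeq\Bbbk$ is bijective.
\end{proof}

Let $\CG^\bullet$ be the dual of~\eqref{complex} and $\CG=H^0(\CG^\bullet)$. The fibres of $\CG$ are the spaces $DE^0$. This sheaf may have torsion, but the torsion is seen by the fibres.

\begin{prop}\label{fibres}
Assume $r\geq1$. Then $\CG^\bullet$ is a resolution of $\CG$. A section of $\CG$ which vanishes in the fibre at every closed point is zero.
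\end{prop}

\begin{proof}
We have $L_2\in\CH$, and $L_1=K_R[1]\oplus(K_P[1]\oplus C)$ with the second summand in $\CH$. Suppose an object of $\CH$ of defect $r$ is written as $V\oplus V_1$, where $V_1$ is its ordinary part, of class $\ell\hh$. Then $\gamma(V\oplus V_1)\geq[V,V]^1+r\ell$. By~\eqref{ray}, a special summand of $K$ contributes at least $2$ to~\eqref{kb}. It now follows from~\eqref{kb} and~\eqref{kc} that, outside codimension two in $\CY_i$, the object $L_i$ has one of the following forms:
\begin{enumerate}
\item[(1)] the rigid object $L\in\CH$ of class $\cc$;
\item[(2)] $V\in\CH$ with $[V,V]^1=1$;
\item[(3)] $V\oplus R$, where $r=1$, $V$ is rigid and $V^+=L$;
\item[(4)] $L^+\oplus R[1]$, where $r=1$ and $i=1$.
\end{enumerate}
Here $R$ is ordinary and simple regular. Form (1) occurs on a dense open set. By Lemma~\ref{smooth}, $\CY_i$ is smooth at all these points. By Lemma~\ref{codim}, form (4) with a fixed $R$ occurs in codimension at least two.

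\emph{The space $E^2$ vanishes outside codimension three.} We have $E^2=\Ext^1(K_R,L_2)$. For fixed $L_2$, the list shows that it vanishes outside codimension two in $\CY_1$. It remains to see that it always vanishes for $L_2=L$. Otherwise there is a non-zero map from $L$ to $\tau K'$, with $K'$ an indecomposable special summand of $K$. Its image is $\tau X$, for some $X$ as in~\eqref{ray}. Then $\langle X,\cc\rangle>0$ gives a non-zero map $\tau X\to\tau L$. The composition $L\to\tau L$ is non-zero, contradicting rigidity.

\emph{The space $E^1$ in codimension at most one.} Here one of the $L_i$ equals $L$. By~\eqref{strict} and Lemma~\ref{plus}, $E^1=0$ except in two situations: $L_1$ has form (4), or $L_2$ has form (3). In both, $\dim E^1=1$, and Lemma~\ref{plus} gives a map $L_1\to L_2$ which is non-zero on $\Hom(R,-)$. Let $\zeta'\in E^0$ be the corresponding composition $N_1'\to L_1\to L_2\to N_2'[1]$. Since $\Ext^1(R,M_1')=0=\Hom(R,M_2')$, we have $\zeta'g\neq0$ for some $g\colon R\to N_1'$. By the Auslander--Reiten formula, also $g'\zeta'\neq0$ for some $g'\colon N_2'\to R$.

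In the first situation $R$ is a summand of $K=\ker\psi_1$. Choose $\xi\colon M_1'\to J$ whose restriction to $K$ is the projection to $R$ followed by $g$. Then $p\xi$ vanishes on $K$. As in Lemma~\ref{smooth}, $\xi$ is therefore part of a tangent vector to $\CY_1$. Along this vector, $\psi_1$ restricts to $\eps g$ on $R$. Since $\eps\zeta'g\neq0$, the class $\zeta'$ does not extend to a cocycle of~\eqref{complex} over $\Bbbk[\eps]$. In the second situation $R$ is a summand of the cokernel of $\psi_2$, and the dual argument with $g'$ gives the same conclusion.

Now take a general point of a prime divisor $\Delta$ on which $E^1\neq0$. Near it, $\CG^\bullet$ is quasi-isomorphic to a map $\CO\to\CO^m$ vanishing on $\Delta$. We have just shown that its differential is non-zero. Hence $\CG\simeq\CO_\Delta\oplus\CO^{m-1}$ near this point.

\emph{Conclusion.} The scheme $\CY_1\times\CY_2$ is reduced and Cohen--Macaulay, and $\CG^\bullet$ is generically exact in negative degrees. So $\CG^{-2}\to\CG^{-1}$ is injective. Its cokernel is locally free in codimension one and has projective dimension at most one. It is thus torsion free, and $\CG^\bullet$ is a resolution. By the Auslander--Buchsbaum formula, the codimension of an associated point of $\CG$ equals the projective dimension of $\CG$ there. So the associated points are generic points of components or of the divisors $\Delta$. A section vanishing in all fibres vanishes at these points, hence is zero.
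\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{ideal} we may assume that we are in the setting of the previous subsection. The scalars of $N_2$ act on $T_N\CD_M$. So it suffices to show that $Z\in T_N\CD_M$ is tangent to $\ov{\CO}_M$ when $Z$ is block diagonal, or lies in one off-diagonal block, with respect to $N_1\oplus N_2$. Vectors with zero class in $\Ext^1(N,N)$ are tangent to the orbit of $N$. As $\Ext^1(N_2,N_1)=0$, this settles one off-diagonal block.

\emph{Step 1: $Z$ is block diagonal.} We have $\Hom(\CA_1,N_2)=0$. So the first block defines a $\Bbbk[\eps]$-point of $\CX_1$. By Lemma~\ref{dual}, the second block likewise defines one of $\CX_2$. The scheme $\CX_1\times\CX_2$ is reduced by Proposition~\ref{reduced}. By Lemma~\ref{points} with $\zeta'=0$, the direct sum maps it to $\ov{\CO}_M$. Hence $Z\in T_N\ov{\CO}_M$.

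In the remaining steps $Z$ lies in the other off-diagonal block, with class $\zeta\in\Ext^1(N_1,N_2)$. By Lemmas~\ref{first} and~\ref{dual}, $\zeta$ satisfies condition (1) of Corollary~\ref{formula} and its dual.

\emph{Step 2: $r=0$.} Write $N_1=N_R\oplus N_I$ with $N_R$ regular and $N_I$ preinjective. Take an ordinary tube containing no summand of $N$. For $X$ in this tube $[X,N]=[X,M]$, so $\zeta f=0$ for all $f\colon X\to N_I$. Every map $\tau^-N_2\to N_I$ factors through a direct sum of representations in the tube. By the Auslander--Reiten formula, $\zeta$ restricts to zero on $N_I$. Thus, up to a vector tangent to the orbit, $Z$ is block diagonal for $(N_2\oplus N_R)\oplus N_I$. Step~1 for the opposite quiver applies.

\emph{Step 3: $r\geq1$.} Let $F$ be a polynomial vanishing on $\ov{\CO}_M$. Over the affine variety $S_1\times S_2$, choose cocycles $Z'$ representing the classes $\zeta'\in\Ext^1(N_1',N_2')$ and depending linearly on $\zeta'$. We may assume that $\zeta$ is represented by $Z$. The part of $F\bigl(\bsmatrix{N_2'&Z'\\0&N_1'}\bigr)$ which is linear in $\zeta'$ is a section $\omega$ of $D\Ext^1(N_1',N_2')$. We must show that $\omega(\zeta)=0$. By Lemma~\ref{points}, $\omega$ vanishes on all the spaces $E^0$. By Proposition~\ref{fibres}, its image in $H^0(\CY_1\times\CY_2,\CG^\bullet)$ is zero.

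We compute this group by tilting. Let $T=\tau^{-n}(\Bbbk Q)$, with $n\geq1$ so large that $\Hom(T,N_2)=0$ and $\Hom(T,D\CA_2)=0$. Shrinking $S_2$, we may assume $\Hom(T,N_2')=0$ throughout. The algebra $\Pi=\End(T)$ is hereditary. For $V_i\in\{M_i',N_i'\}$, the derived equivalence given by $T$ yields
\[
\Hom(T,V_1)\otimes^{\mathbf L}_\Pi\Hom(V_2,\tau T)\simeq D\Ext^1(V_1,V_2).
\]
Explicitly, $g\otimes g'$ is sent to the form $\zeta'\mapsto\operatorname{tr}(g'\zeta'g)$, where $\operatorname{tr}\colon\Ext^1(T,\tau T)\to\Bbbk$ is the Auslander--Reiten trace. This map is defined in families. Therefore $\CG^\bullet\simeq\mathcal F_1\boxtimes^{\mathbf L}_\Pi\mathcal F_2$, where $\mathcal F_1$ and $\mathcal F_2$ are the complexes of Proposition~\ref{linear} for $G=T$ and $G=D\tau T$. They have no cohomology in positive degrees, so the K\"unneth formula gives
\[
H^0(\CY_1\times\CY_2,\CG^\bullet)=H^0(\CY_1,\mathcal F_1)\otimes_\Pi H^0(\CY_2,\mathcal F_2).
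\]

Similarly, $\omega$ belongs to $H^0(S_1,\Hom(T,N_1'))\otimes_\Pi H^0(S_2,\Hom(N_2',\tau T))$. Both maps of Proposition~\ref{linear} are onto, and their tensor product kills $\omega$. So $\omega$ is a sum of tensors $g\otimes g'$ in which $g$ or $g'$ lies in the kernel of the respective map. Evaluate at $(N_1,N_2)$. If $g$ lies in the kernel, then Proposition~\ref{linear} and condition (1) give $\zeta g=0$. If $g'$ does, the dual condition gives $g'\zeta=0$. Hence $\omega(\zeta)=0$, and $Z\in T_N\ov{\CO}_M$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} M.~Auslander and S.~O.~Smal\o, \emph{Almost split sequences in subcategories}, J. Algebra 69 (1981).
\bibitem{BZ} G.~Bobi\'nski and G.~Zwara, \emph{Tangent spaces of orbit closures for representations of Dynkin quivers of type $\mathbb D$}, arXiv preprint, August 2021.
\bibitem{Bquad} K.~Bongartz, \emph{Algebras and quadratic forms}, J. London Math. Soc. 28 (1983).
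\bibitem{Bdeg} K.~Bongartz, \emph{Degenerations for representations of tame quivers}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).
\bibitem{Bext} K.~Bongartz, \emph{On degenerations and extensions of finite dimensional modules}, Adv. Math. 121 (1996).
\bibitem{CS} W.~Crawley-Boevey and J.~Sauter, \emph{On quiver Grassmannians and orbit closures for representation-finite algebras}, Math. Z. 285 (2017).
\bibitem{Do} S.~Donkin, \emph{Polynomial invariants of representations of quivers}, Comment. Math. Helv. 69 (1994).
\bibitem{Hap} D.~Happel, \emph{Triangulated categories in the representation theory of finite dimensional algebras}, Cambridge Univ. Press, 1988.
\bibitem{KP} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes of matrices are normal}, Invent. Math. 53 (1979).
\bibitem{LM} V.~Lakshmibai and P.~Magyar, \emph{Degeneracy schemes, quiver schemes, and Schubert varieties}, Internat. Math. Res. Notices (1998).
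\bibitem{RZ} Ch.~Riedtmann and G.~Zwara, \emph{Orbit closures and rank schemes}, Comment. Math. Helv. 88 (2013).
\bibitem{Rin} C.~M.~Ringel, \emph{Tame algebras and integral quadratic forms}, Lecture Notes in Math. 1099, Springer, 1984.
\bibitem{Ta} T.~Tanisaki, \emph{Defining ideals of the closures of the conjugacy classes and representations of the Weyl groups}, T\^ohoku Math. J. 34 (1982).
\bibitem{Te} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem{We} J.~Weyman, \emph{The equations of conjugacy classes of nilpotent matrices}, Invent. Math. 98 (1989).
\bibitem{Zu} A.~N.~Zubkov, \emph{The Razmyslov--Procesi theorem for quiver representations}, Fundam. Prikl. Mat. 7 (2001).
\bibitem{Zext} G.~Zwara, \emph{Degenerations of finite-dimensional modules are given by extensions}, Compositio Math. 121 (2000).
\bibitem{Zuni} G.~Zwara, \emph{Unibranch orbit closures in module varieties}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
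\bibitem{Zkr} G.~Zwara, \emph{An orbit closure for a representation of the Kronecker quiver with bad singularities}, Colloq. Math. 97 (2003).
\end{thebibliography}

\end{document}
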